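\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\ex}{\operatorname{exit}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bp}{\mathbf p}
\newcommand{\be}{\mathbf e}

\title{Truthful Matching Mechanisms Have\\ Polynomial Metric Distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In metric matching, $n$ agents rank $n$ items by distance in an unknown metric space, and a mechanism must use the rankings to find a matching of small total length. How well can it do if no agent is to gain from lying? Random Serial Dictatorship (RSD) is truthful and has distortion at most $n$. The best known lower bound is $2^{\Omega(\sqrt{\log n})}$, which leaves room for a truthful mechanism with subpolynomial distortion.

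We show that there is no such mechanism. Every truthful-in-expectation mechanism has distortion $\Omega(n^{1/7})$. This holds even on the real line, where distortion $3$ is achievable without truthfulness. For mechanisms that are also ex-post Pareto optimal, we raise the bound to $n^{1/2-o(1)}$. If there may be a few more items than agents, as in the original formulation of the problem, we raise it to $n^{1-o(1)}$, so RSD has the optimal exponent in this class. The proofs perturb an instance at random until truthfulness implies approximate envy-freeness, and then show that envy-free assignments are expensive.
\end{abstract}

\section{Introduction}

When a school district assigns seats or a university assigns rooms, the input comes from the people who must live with the result. Designers of such markets therefore value \emph{truthful} mechanisms, under which nobody benefits from submitting a false ranking. The standard example is \emph{Random Serial Dictatorship} (RSD) \cite{AS98}: agents are called in a random order, and each takes the best item that is left. RSD is also \emph{ex-post Pareto optimal}, meaning that its output can never be improved for one agent without hurting another.

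The \emph{metric distortion} framework measures how much welfare such a mechanism gives up. Agents and items are points of a hidden metric space, and each agent reports the items in order of distance. The distortion of a mechanism is the worst-case ratio between the expected total length of its matching and that of the shortest matching.

Caragiannis, Filos-Ratsikas, Frederiksen, Hansen, and Tan \cite{CFFHT} introduced this problem in order to study truthful mechanisms, and proved that RSD has distortion at most $n$. No truthful mechanism is known to do better. The survey of Anshelevich, Filos-Ratsikas, Shah, and Voudouris \cite[Open Problem~2]{AFSV} asks for the best possible distortion, first without and then with truthfulness. Anari, Charikar, and Ramakrishnan \cite{ACR} proved a lower bound of $\Omega(\log n)$ for all mechanisms.

Recently, Charikar, Haqi, Hastings, Huang, and Ramakrishnan \cite{CHHHR} gave a mechanism with distortion $O(n^{\log_4 3})$ that comes with no incentive guarantee. They also showed that RSD has distortion $\Omega(n/\sqrt{\log n})$ and that every truthful mechanism has distortion $2^{\Omega(\sqrt{\log n})}$. They conjectured that every truthful, ex-post Pareto optimal mechanism has distortion $\tilde\Omega(n)$. It remained open whether polynomial distortion is a defect of RSD or a consequence of truthfulness itself.

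\subsection{Our contributions and technical overview}

We show that it is a consequence of truthfulness. Table~\ref{tab} summarizes the bounds.

\subsubsection{A polynomial lower bound for all truthful mechanisms}

\begin{theorem}\label{thm:main}
Every truthful-in-expectation matching mechanism has distortion $\Omega(n^{1/7})$, even on instances whose agents and items lie on the real line.
\end{theorem}

Hence the optimal distortion of truthful mechanisms is $n^{\Theta(1)}$. The theorem assumes no form of efficiency or symmetry. On the line, a deterministic mechanism achieves distortion $3$ \cite{FGLRV}. The rankings thus carry enough information to find a good matching, and the polynomial loss is due to incentives alone.

The hard instance has roughly $Kx^3$ agents and equally many items at each point $x\in\{1,\dots,R\}$, except that $K$ items are moved from $1$ to $0$. The optimum is $K$. Suppose for a moment that the mechanism is \emph{envy-free}. We show that every envy-free assignment on the line is a nonnegative combination of simple operations, each of which closes an interval and sends the agents inside it to the nearest open point. Closing an interval moves its left half to the left and its right half to the right. The right half is more populous, by enough that the sum over agents of a potential $\psi(x)\approx x^{4/15}$ cannot decrease.

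The only exceptions are intervals that reach the right end of the instance, where $\psi$ has slope about $R^{-11/15}$. But a perfect matching must fill the items at $0$, so it must decrease the total potential by $K$. Doing so at that slope takes $\Omega(KR^{11/15})$ units of travel. This already gives the following.

\begin{corollary}\label{cor:ef}
Every envy-free matching mechanism has distortion $\Omega(n^{11/60})$, even on the line.
\end{corollary}

A truthful mechanism need not be envy-free. An agent who impersonates her neighbor changes the number of reports of each kind, and the mechanism may react to that change. We prevent this by adding random noise to the populations, so that a single impersonation is statistically almost invisible (Section~\ref{sec:smooth}). Noise displaces agents from their items and so raises the optimum. We arrange it along a binary tree, which keeps its cost at $\tilde O(R)$.

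\subsubsection{Pareto optimal mechanisms and the optimality of RSD}

The model of \cite{CFFHT} only requires that there be at least as many items as agents. We call an instance \emph{square} if the two numbers are equal, and otherwise say that it has \emph{spare items}.

\begin{theorem}\label{thm:po}
There is a function $\xi(n)=\exp(O(\sqrt{\log n}\,\log\log n))$ such that every truthful-in-expectation, ex-post Pareto optimal mechanism has distortion
\begin{enumerate}
\item[(a)] at least $n/\xi(n)$ on instances with at most $\xi(n)$ spare items;
\item[(b)] at least $\sqrt n/\xi(n)$ on square instances.
\end{enumerate}
\end{theorem}

RSD has distortion at most $n$ with spare items \cite{CFFHT}, so the exponent in part (a) is optimal. In that model, this confirms the conjecture of \cite{CHHHR} up to a factor $n^{o(1)}$. The conjecture was stated for square instances, and there we obtain only part (b). Remark~\ref{rem:barrier} explains why our method stops at $\sqrt n$.

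The construction starts from the branching instance that \cite{CHHHR} use against RSD. In that instance a location has many parents, and a general mechanism could undo the cascade by sending displaced agents back to a different parent. We unfold the instance into a tree, where Pareto optimality forbids such moves. A single deep tree would have too many locations, so we chain together many shallow ones.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}lcccl@{}}
\toprule
 & \multicolumn{2}{c}{Previous} & This paper & Pointer\\
\cmidrule(lr){2-3}
 & Lower bound & Upper bound & Lower bound & \\
\midrule
Truthful & $2^{\Omega(\sqrt{\log n})}$ & $n$ & $\Omega(n^{1/7})$ & Theorem~\ref{thm:main}\\
Envy-free & $2^{\Omega(\sqrt{\log n})}$ & $O((10/9)^{n/2})$ & $\Omega(n^{11/60})$ & Corollary~\ref{cor:ef}\\
Truthful, Pareto optimal & $2^{\Omega(\sqrt{\log n})}$ & $n$ & $n^{1/2-o(1)}$ & Theorem~\ref{thm:po}(b)\\
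\quad with spare items & $2^{\Omega(\sqrt{\log n})}$ & $n$ & $n^{1-o(1)}$ & Theorem~\ref{thm:po}(a)\\
\bottomrule
\end{tabular}
\caption{Distortion of randomized mechanisms. The upper bound $n$ is from \cite{CFFHT}. The other previous bounds are from \cite{CHHHR}.}
\label{tab}
\end{table}

\subsection{Related work}

\paragraph{Truthful metric matching.}
The closest result to ours is the $2^{\Omega(\sqrt{\log n})}$ bound of \cite{CHHHR}. It also places growing groups on a line and lets an agent impersonate the next group. That proof controls the instance after the lie by applying the distortion guarantee to it. As a result, the ratio between consecutive group sizes must exceed the distortion being proved, which limits the bound. A lower bound of $2^n-1$ is known for \emph{deterministic} truthful mechanisms that are Pareto optimal \cite{CHHHR} or serializable \cite{ACR}.

\paragraph{Incentives and envy in large markets.}
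The link between incentive compatibility and envy-freeness in large random economies is well known; see Jackson and Kremer \cite{JK} and Azevedo and Budish \cite{AB}. We need a version for finite markets that has multiplicative error and barely changes the optimum. For this we borrow two tools from differential privacy: noise with exponential tails \cite{DMNS}, and its arrangement on a binary tree \cite{DNPR,CSS}.

\section{Preliminaries}

An instance consists of $n$ agents, at least $n$ items, and a strict ranking of the items for each agent. Instances are square unless stated otherwise. A matching $M$ gives each agent $a$ a distinct item $M(a)$. A mechanism maps each instance to a distribution over matchings. Throughout, $n$ is sufficiently large.

\paragraph{Distortion.}
A pseudometric $d$ on agents and items is \emph{consistent} with an instance if every ranking lists the items by nondecreasing distance. The cost of $M$ is $\sum_a d(a,M(a))$, and $\OPT$ is the least cost of a matching. The distortion of a mechanism is the supremum of its expected cost divided by $\OPT$, over instances with $n$ agents and consistent pseudometrics.

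\paragraph{Truthfulness and envy-freeness.}
We use the definition of \cite{CHHHR}. A mechanism is \emph{truthful-in-expectation}, or simply truthful, if for every instance and consistent $d$, no agent $a$ can lower $\E[d(a,M(a))]$ by changing her report. It is \emph{envy-free} if $\E[d(a,M(a))]\le\E[d(a,M(a'))]$ always holds for all agents $a,a'$.

Let $S$ be a prefix of $a$'s ranking. Put $a$ at distance $2$ from the items outside $S$, and let all other distances between distinct points be $1$. This metric is consistent. So under a truthful mechanism, no misreport increases $a$'s probability of receiving an item of $S$. Under an envy-free mechanism, no other agent is more likely than $a$ to receive an item of $S$.

\paragraph{Pareto optimality.}
A matching is Pareto optimal if no other matching gives every agent an item that she ranks at least as high. A mechanism is ex-post Pareto optimal if it only outputs such matchings.

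\paragraph{Anonymity.}
Relabeling the agents uniformly at random before running a mechanism preserves all of these properties and does not increase the distortion \cite{FFZ,CHHHR}. We therefore assume that mechanisms are \emph{anonymous}: an agent's lottery depends only on her report and the multiset of other reports.

\paragraph{Sites and menus.}
Our instances live on a finite metric space $V$ of \emph{sites}, with $m_y$ items at site $y$. Agents occupy a subset $U\subseteq V$. For each $x\in U$ we fix an order of $V$ by distance from $x$, starting with $x$, and call its initial segments the \emph{prefixes of $x$}. An agent at $x$ ranks items by this order, with a fixed order inside each site. An instance is then described by its \emph{population} $\bp\in\mathbb Z_{\ge0}^U$, where $p_x$ is the number of agents at $x$. We write $\be_x$ for the unit vector of site $x$.

\begin{definition}[Menu]
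A \emph{menu} is a family $\pi=(\pi_x)_{x\in U}$ of probability distributions on $V$ such that $\pi_x(P)\ge\pi_z(P)$ for all $x,z\in U$ and every prefix $P$ of $x$.
\end{definition}

Thus a menu is an envy-free family of lotteries, with no capacity constraints. A convex combination of menus is a menu.

\section{From Truthfulness to Approximate Envy-Freeness}\label{sec:smooth}

Fix a truthful mechanism, the sites and items, and a base population $\ba$ of $n$ agents with $a_x\ge1$ for all $x\in U$. Let $L=10\ln n$.

Choose a tree on $U$ with root $\rho$, and write $v^-$ for the parent of $v$. For each $v\ne\rho$, choose a positive integer $\nu_v$. Let the $Z_v$ be independent random integers with
\[
\Pr[Z_v=j]\ \propto\ e^{-L|j|/\nu_v}\qquad(-\nu_v\le j\le\nu_v).
\]
The \emph{perturbed population} moves $Z_v$ agents across each edge:
\[
\bp=\ba+\sum_{v\neq\rho}Z_v(\be_v-\be_{v^-}).
\]
It has $n$ agents, and $\E[\bp]=\ba$. Let $F(x,y)$ be the expected number of agents at $x$ who receive an item at $y$. The expectation is over both $\bp$ and the mechanism.

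\begin{lemma}[Smoothing]\label{lem:smooth}
Let $\operatorname{path}(x)$ be the set of nonroot vertices on the path from $x$ to $\rho$. Suppose that numbers $\eta_x\in(0,1]$ satisfy, for each $x\in U$,
\begin{equation}\label{eq:conds}
\sum_{v\in\operatorname{path}(x)}\frac L{\nu_v}\le\frac{\eta_x}4
\qquad\text{and}\qquad
\sum_{v\ne\rho\,:\,x\in\{v,v^-\}}\nu_v\le\frac{\eta_xa_x}4 .
\end{equation}
Then $\bp$ is always nonnegative, and there is a menu $\pi$ such that
\[
|a_x\pi_x(y)-F(x,y)|\le\eta_xF(x,y)+n^{-8}\qquad\text{for all }x\in U,\ y\in V.
\]
\end{lemma}

\begin{proof}
The second condition gives $|p_x-a_x|\le\eta_xa_x/4$, so $\bp\ge0$.

For a population $\tau$ of $n-1$ agents, let $\pi^\tau_x(y)$ be the probability that one further agent receives an item at $y$ when she reports the ranking of site $x$. By truthfulness, $\pi^\tau$ is a menu. Let $\mu$ be the law of $\bp$, and define the menu $\pi=\sum_\tau\mu(\tau+\be_\rho)\,\pi^\tau$. Using anonymity for the second identity,
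\begin{equation}\label{eq:twosums}
a_x\pi_x(y)=\sum_\tau a_x\,\mu(\tau+\be_\rho)\,\pi_x^\tau(y),
\qquad
F(x,y)=\sum_\tau(\tau_x+1)\,\mu(\tau+\be_x)\,\pi^\tau_x(y).
\end{equation}
We compare these sums term by term. A population determines the values $Z_v$. Passing from $\tau+\be_\rho$ to $\tau+\be_x$ adds one to $Z_v$ for each $v\in\operatorname{path}(x)$ and changes nothing else. If both populations are in the support of $\mu$, then \eqref{eq:conds} gives
\[
1-\eta_x\le\frac{e^{-\eta_x/4}}{1+\eta_x/4}
\le\frac{a_x\,\mu(\tau+\be_\rho)}{(\tau_x+1)\,\mu(\tau+\be_x)}
\le\frac{e^{\eta_x/4}}{1-\eta_x/4}\le1+\eta_x .
\]
These terms contribute at most $\eta_xF(x,y)$ to the difference.

If exactly one of the two populations is in the support, then it has $|Z_v|=\nu_v$ for some $v$. The sign is positive for $\tau+\be_\rho$ and negative for $\tau+\be_x$. Each of these two events has probability at most $|U|e^{-L}\le n^{-9}$. Such terms therefore contribute between $0$ and $n^{-8}$ to each sum in \eqref{eq:twosums}.
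\end{proof}

\section{A Polynomial Lower Bound on the Line}

In this section we prove Theorem~\ref{thm:main}. The sites are $V=\{0,\dots,R\}$ with the usual distance, and $U=\{1,\dots,R\}$. Ties are broken to the right, so the order of site $x$ is $x,x+1,x-1,x+2,x-2,\dots$, omitting points outside $V$. All intervals below are nonempty intervals of integers.

\subsection{Menus on the Line}

For an interval $I\subsetneq V$ and $x\in I\cap U$, let $\ex_I(x)$ be the first site outside $I$ in the order of $x$.

\begin{lemma}[Interval decomposition]\label{lem:intervals}
For every menu $\pi$ there are weights $w_I\ge0$ on the intervals $I\subsetneq V$ such that, for all $x\in U$ and $y\ne x$,
\[
\pi_x(y)=\sum_{I\ni x\,:\,\ex_I(x)=y}w_I .
\]
\end{lemma}

\begin{proof}
Let $Q(I)=\min_{z\in U}\pi_z(V\setminus I)$ for intervals $I\subseteq V$, and $Q(I)=0$ for intervals not contained in $V$. Then $Q$ is nonincreasing under inclusion, and $Q(P)=\pi_x(V\setminus P)$ whenever $P$ is a prefix of $x$. For $[l,r]\subseteq V$ put
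\[
w_{[l,r]}=Q[l,r]-Q[l-1,r]-Q[l,r+1]+Q[l-1,r+1].
\]
We have $w_V=0$. If $l=0$ or $r=R$, then $w_{[l,r]}\ge0$ by monotonicity. Otherwise $[l,r]$ and $[l-1,r+1]$ are both prefixes of $z=\lfloor(l+r)/2\rfloor$, so
\[
Q[l,r]+Q[l-1,r+1]=\pi_z(V\setminus[l-1,r])+\pi_z(V\setminus[l,r+1])\ge Q[l-1,r]+Q[l,r+1].
\]
Thus all weights are nonnegative. By telescoping, $Q(P)=\sum_{I\supseteq P}w_I$ for every interval $P\subseteq V$.

Now let $P$ be the set of sites that $x$ ranks above $y$. Then $\pi_x(y)=Q(P)-Q(P\cup\{y\})$, which is the total weight of the intervals that contain $P$ but not $y$. These are exactly the intervals $I\ni x$ with $\ex_I(x)=y$.
\end{proof}

\subsection{A Potential That Drifts to the Right}

Set
\[
\gamma=\frac{11}{15},\qquad \alpha_x=(x+1)^4-x^4,\qquad \psi(x)=\sum_{t=1}^xt^{-\gamma}.
\]
For $x\ge1$ we have $x^3\le\alpha_x\le15x^3$ and $\psi(x)\le4x^{1-\gamma}$. Since $\psi$ is concave and $\psi(0)=0$,
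\begin{equation}\label{eq:lip}
|\psi(y)-\psi(x)|\le\frac{\psi(x)}x\,|y-x|\le4x^{-\gamma}|y-x|\qquad(x\ge1,\ y\ge0).
\end{equation}
The next lemma is the core of the proof. It shows that with $\alpha_x$ agents at each $x$, closing an interior interval increases the total potential, with some room to spare.

\begin{lemma}[Interior intervals]\label{lem:gain}
Let $J=[l,r]$ with $1\le l\le r\le R-1$, and let $c=\lceil(l+r)/2\rceil$. Then
\[
G(J):=\sum_{x\in J}\alpha_x\bigl(\psi(\ex_J(x))-\psi(x)\bigr)\ \ge\ \tfrac18\,c^{2-\gamma}|J|^2 .
\]
\end{lemma}

\begin{proof}
The sites $x\ge c$ exit to $r+1$ and the others to $l-1$. Collecting the coefficient of each increment $t^{-\gamma}$ of $\psi$ gives
\[
G(J)=\sum_{t=l}^{r+1}(t^4-c^4)\,t^{-\gamma}.
\]
Let $u=c-l$, so that $0\le u\le c-1$. Either $|J|=2u$ and the sum ends at $t=c+u$, or $|J|=2u+1$ and it has one more term. The terms with $|t-c|\le u$ add up to
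\[
G_0=c^{4-\gamma}\sum_{j=1}^ug(j/c),\qquad
g(s)=(1+s)^{4-\gamma}+(1-s)^{4-\gamma}-(1+s)^{-\gamma}-(1-s)^{-\gamma}.
\]

By the binomial series, $g(s)=b_1s^2-\sum_{i\ge2}b_is^{2i}$ on $[0,1)$. Here $b_1=12-8\gamma>6$, and for $i\ge2$,
\[
b_i=\frac2{(2i)!}\Bigl[\,\prod_{t=0}^{2i-1}(t+\gamma)-\prod_{t=0}^3(t+1-\gamma)\prod_{t=0}^{2i-5}(t+\gamma)\Bigr].
\]
Since $1-\gamma<\gamma$, comparing factors shows that $b_i>0$. The value of $\gamma$ was chosen so that
\[
\int_0^1g(s)\,ds=\int_0^2\bigl(t^{4-\gamma}-t^{-\gamma}\bigr)dt
=2^{1-\gamma}\Bigl(\frac{16}{5-\gamma}-\frac1{1-\gamma}\Bigr)=0 .
\]
By monotone convergence, this says that $\sum_{i\ge2}b_i/(2i+1)=b_1/3$.

Suppose $u\ge1$. For $i\ge2$, convexity of $t^{2i}$ and the bound $c\ge u+1$ give
\[
\sum_{j=1}^u(j/c)^{2i}\le\frac{(u+\frac12)^{2i+1}}{(2i+1)\,c^{2i}}\le\frac{(u+\frac12)^5}{(2i+1)\,c^2(u+1)^2}.
\]
Also $\sum_{j=1}^u(j/c)^2=u(u+\frac12)(u+1)/(3c^2)$. Therefore
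\[
G_0\ge c^{2-\gamma}\cdot\frac{b_1}3\bigl(u+\tfrac12\bigr)\cdot\frac{u(u+1)^3-(u+\frac12)^4}{(u+1)^2}\ge\tfrac12\,c^{2-\gamma}u^2,
\]
where we used $u(u+1)^3-(u+\frac12)^4\ge u^3$ and $(u+1)^2\le4u^2$. The final bound on $G_0$ is trivially true for $u=0$ as well.

If $|J|=2u$, this proves the lemma. If $|J|=2u+1$, then $G_0\ge0$, and the remaining term $t=c+u+1\le2c$ is at least
\[
4c^3(u+1)(2c)^{-\gamma}\ge2c^{2-\gamma}(u+1)^2\ge\tfrac12\,c^{2-\gamma}|J|^2.\qedhere
\]
\end{proof}

We now add a small multiple of the distance traveled, which pays for the intervals that reach $R$. Let $\kappa=1/480$, and for $x\in U$ and $y\in V$ define
\[
\Phi(x,y)=\psi(y)-\psi(x)+\bigl(20R^{-\gamma}-\kappa x^{-1-\gamma}\bigr)|y-x| .
\]
The term with $\kappa$ records the room to spare in Lemma~\ref{lem:gain}. It will absorb part of the error from smoothing.

\begin{lemma}[Drift inequality]\label{lem:drift}
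Let $K>0$. Suppose that $a_x=K\alpha_x$ for $1\le x<R$ and $a_R\ge K\alpha_R$. Then every menu $\pi$ satisfies
\[
\sum_{x\in U}\sum_{y\in V}a_x\pi_x(y)\,\Phi(x,y)\ge0 .
\]
\end{lemma}

\begin{proof}
Since $\Phi(x,x)=0$, by Lemma~\ref{lem:intervals} it suffices to prove $\sum_{x\in I\cap U}a_x\Phi(x,\ex_I(x))\ge0$ for each interval $I\subsetneq V$.

\emph{Case 1: $R\notin I$.} Let $J=I\cap U$, which we may assume is nonempty, and let $c$ be as in Lemma~\ref{lem:gain}. Either $I=J$, or $0\in I$ and every site exits to the right. In both cases, each $x\in J$ has $\ex_I(x)\ge\ex_J(x)$ and $|\ex_I(x)-x|\le|J|$. The potential terms thus add up to at least $KG(J)$. Since $x\le2c$ on $J$, the terms with $\kappa$ subtract at most
\[
\kappa K\sum_{x\in J}15x^{2-\gamma}|J|\le60\kappa K\,c^{2-\gamma}|J|^2\le KG(J).
\]

\emph{Case 2: $I=[l,R]$ with $l\ge1$.} Every site exits to $l-1$. By \eqref{eq:lip}, the sum is at least
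\[
\sum_{x=1}^R\omega_x\bigl(20R^{-\gamma}-5x^{-\gamma}\bigr),\qquad\text{where }\omega_x=a_x\max\{x-l+1,0\}.
\]
The weights $\omega_x$ are nondecreasing and $x^{-\gamma}$ is decreasing. By Chebyshev's sum inequality, the $\omega$-weighted mean of $x^{-\gamma}$ is at most its unweighted mean $\psi(R)/R\le4R^{-\gamma}$. So the sum is nonnegative.
\end{proof}

\subsection{Putting Everything Together}

\paragraph{The instance.}
Let $K$ and $R\ge2$ be positive integers with $K(R+1)^4\le n$. The base population has $a_x=K\alpha_x$ for $1\le x<R$, and all remaining agents are at $R$. Thus $a_R\ge K\alpha_R$. The numbers of items are $m_0=K$, $m_1=a_1-K$, and $m_x=a_x$ for $x\ge2$. Note that
\begin{equation}\label{eq:balance}
\sum_ym_y\psi(y)-\sum_xa_x\psi(x)=-K .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:ef}]
Take $K=1$ and $R$ as large as possible, so that $R=\Theta(n^{1/4})$ and $\OPT=1$. On the base population, the lotteries of an envy-free mechanism form a menu. By Lemma~\ref{lem:drift} and \eqref{eq:balance}, the expected cost is at least $R^\gamma/20=\Omega(n^{11/60})$.
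\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $R=2^k$ and $K=k^4R$, with $k$ the largest integer for which $K(R+1)^4\le n$. Then $n=\Theta(k^4R^5)$ and $L=O(k)$.

\paragraph{The noise.}
Let $\ell(j)$ be the largest power of two that divides $j$. Root a tree on $U$ at $1$ by setting $v^-=v-\ell(v-1)$. In other words, passing to the parent clears the lowest nonzero bit of $v-1$. The depth and the maximum degree of this tree are at most $k$. Let
\[
\nu_v=\bigl\lceil k^3(R/v)^\gamma\bigr\rceil,\qquad
\eta_x=\frac\kappa{25}\Bigl(\frac1x+\Bigl(\frac xR\Bigr)^{\gamma}\Bigr).
\]
Every $v\in\operatorname{path}(x)$ has $v\le x$, so the first sum in \eqref{eq:conds} is at most $(L/k^2)(x/R)^\gamma\le\eta_x/4$. The second sum is at most $2k^4R^\gamma=o(K)$, whereas $\eta_xa_x\ge\kappa K/25$. Hence Lemma~\ref{lem:smooth} applies.

\paragraph{The optimum stays small.}
The base population has a matching of cost $K$. By the triangle inequality for transportation cost, every perturbed population satisfies
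\[
\OPT\le K+\sum_{v=2}^R\nu_v\,\ell(v-1)\le K+2k^3R^\gamma\sum_{j=1}^{R-1}\ell(j)\,j^{-\gamma}.
\]
For each $0\le i<k$, the indices with $\ell(j)=2^i$ contribute at most $2^{i(1-\gamma)}\psi(R/2^i)\le4R^{1-\gamma}$ to the last sum. Thus $\OPT\le K+8k^4R=9K$.

\paragraph{The mechanism's cost is large.}
By \eqref{eq:lip}, $|\Phi(x,y)|\le25x^{-\gamma}|y-x|$. It follows that $\eta_x|\Phi(x,y)|\le\kappa(x^{-1-\gamma}+R^{-\gamma})|y-x|$, and so
\[
\Phi(x,y)+\eta_x|\Phi(x,y)|\le\psi(y)-\psi(x)+21R^{-\gamma}|y-x| .
\]
Moreover, $n^{-8}\sum_{x,y}|\Phi(x,y)|\le50R^3n^{-8}\le1$. Applying Lemma~\ref{lem:drift} to the menu of Lemma~\ref{lem:smooth} gives
\begin{align*}
0\le\sum_{x,y}a_x\pi_x(y)\Phi(x,y)
&\le1+\sum_{x,y}F(x,y)\Bigl(\psi(y)-\psi(x)+21R^{-\gamma}|y-x|\Bigr)\\
&=1-K+21R^{-\gamma}\sum_{x,y}F(x,y)\,|y-x| .
\end{align*}
The equality uses \eqref{eq:balance}, because $F$ has row sums $\E[p_x]=a_x$ and column sums $m_y$.

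The last sum is the expected cost of the mechanism on the perturbed population. Hence on some realization of $\bp$ the expected cost is at least $(K-1)R^\gamma/21$, while $\OPT\le9K$. The distortion is therefore
\[
\Omega(R^\gamma)=\Omega\bigl((n/\log^4n)^{11/75}\bigr),
\]
which is $\Omega(n^{1/7})$ because $11/75>1/7$.
\end{proof}

\section{Pareto Optimal Mechanisms}

We now prove Theorem~\ref{thm:po}. Fix a truthful, ex-post Pareto optimal mechanism. The plan is to force a cascade in which displaced agents take the items of other agents, who are twice as far from the free items. Each stage of the construction makes $h$ such steps. Up to factors polynomial in $h$, a stage multiplies distances by $2^h$, the population by $(e/2)^h$, and the number of displaced agents by $(\sqrt e/2)^h$. These rates are taken from the analysis of RSD in \cite{CHHHR}.

We prove both parts at once. For an integer $h$, put
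\[
N=h^2,\qquad\lambda=\frac1{2h},\qquad X=e^{N/2},\qquad
Y=\begin{cases}1&\text{in part (a)},\\ X&\text{in part (b)}.\end{cases}
\]
Choose the largest $h$ with $h^{10h}XY\le n$. Then $h=\Theta(\sqrt{\log n})$ and
\begin{equation}\label{eq:size}
XY\ge n\,h^{-O(h)} .
\end{equation}

\subsection{A Chain of Trees}

\paragraph{Sites.}
For $0\le i<h$, \emph{stage $i$} has a site $(i,S)$ for each $S\subseteq\{1,\dots,N\}$ with $|S|\le h$. Its \emph{root} is $\rho_i=(i,\varnothing)$, and its \emph{terminals} are the sites with $|S|=h$. There are two further sites, $\rho_h=(h,\varnothing)$ and $o$. We let $U=V\setminus\{o\}$. Note that $|V|\le h^{3h}$.

If $i<h$ and $|S|<h$, the \emph{successors} of $(i,S)$ are the sites $(i,S\cup\{j\})$ with $\max S<j\le N$, where $\max\varnothing=0$. This makes each stage a rooted tree. The \emph{ancestors} of a site are its proper ancestors in that tree. Each terminal of stage $i$ has the single successor $\rho_{i+1}$.

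\paragraph{The metric.}
Let $f(i,S)=2^{ih+|S|}$ and $f(o)=0$. Write $u<v$ if $u$ is an ancestor of $v$, or if $u=o\ne v$. For distinct sites define
\[
d(u,v)=\begin{cases}|f(u)-f(v)|&\text{if $u<v$ or $v<u$},\\ \max\{f(u),f(v)\}&\text{otherwise}.\end{cases}
\]
Since $f$ doubles along each tree edge,
\begin{equation}\label{eq:far}
d(v,w)\ge f(v)\quad\text{unless }w\le v .
\end{equation}
The triangle inequality $d(u,v)\le d(u,w)+d(w,v)$ is clear when $u$ and $v$ are comparable, because $d$ dominates differences of $f$. Suppose they are incomparable, with $d(u,v)=f(v)$. By \eqref{eq:far} we may assume $w\le v$. Then $u\not\le w$, so $d(u,w)+d(w,v)\ge f(w)+(f(v)-f(w))$, as needed. The diameter is $2^N$, and every other site is at distance $2^N$ from $\rho_h$.

\paragraph{Preferences.}
Site $x$ ranks itself first. It then ranks its ancestors from nearest to farthest, its successors by increasing $j$, the site $o$, and the remaining sites by distance. This is consistent with $d$. Ancestors are closer than $f(x)$, successors and $o$ are at distance exactly $f(x)$, and \eqref{eq:far} covers the rest.

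\paragraph{Agents.}
Let $\Lambda=\lceil\binom Nh\lambda^h\rceil$. By Stirling's formula, $\binom Nh\lambda^h\sim(e/2)^h/\sqrt{2\pi eh}$, so for large $h$,
\begin{equation}\label{eq:stirling}
\frac{(e/2)^h}{6\sqrt h}\le\binom Nh\lambda^h\le\Lambda\le(e/2)^h .
\end{equation}
Let $q$ be the least multiple of $(2h)^h$ with $q\ge h^{9h}2^NY/X$, and put
\[
a_{(i,S)}=q\,\Lambda^i\lambda^{|S|}.
\]
These are integers, each at least $h^{7h}$. Their sum is at most $(h+1)(1+\lambda)^Nq\Lambda^h\le h^{10h}XY\le n$. We increase $a_{\rho_h}$ to make the sum exactly $n$. For each $i<h$, the terminals of stage $i$ together hold at most $a_{\rho_{i+1}}$ agents.

We perturb $\ba$ along the star centered at $\rho_0$, with $\nu_v=\nu:=h^4$ and $\eta_x=\eta:=1/(4h)$ throughout. Since $L=O(h^2)$ and $|V|\nu\le h^{3h+4}$, the conditions \eqref{eq:conds} hold. Put $\Delta=3\nu|V|$, and note that $\Delta|V|\le h^{7h}$.

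\paragraph{Items.}
There are no items at $\rho_0$. Every other $v\in U$ has $m_v=a_v+2\nu$ items, so that always $\nu\le m_v-p_v\le3\nu$. Finally,
\[
m_o=\begin{cases}q+2\nu(|U|-1)&\text{in part (a)},\\ q-2\nu(|U|-1)&\text{in part (b)}.\end{cases}
\]
There are $h^{O(h)}$ spare items in part (a), and none in part (b).

All agents outside $\rho_0$ can be matched at their own sites. In part (a), the agents at $\rho_0$ all fit at $o$, at distance $1$. In part (b), they fill $o$ and at most $\Delta$ other items, at total cost at most $q+\Delta2^N$. In both parts, every realization of $\bp$ therefore has
\begin{equation}\label{eq:opt}
\OPT\le2q .
\end{equation}

\subsection{Forcing the Cascade}

Pareto optimality enters only through the following lemma.

\begin{lemma}[Few agents move backward]\label{lem:back}
For every realization of $\bp$, every Pareto optimal matching, and every site $x$, at most $\Delta$ agents at $x$ are matched at ancestors of $x$.
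\end{lemma}

\begin{proof}
Draw an arc $u\to v$ for each agent at $u$ who is matched at $v\ne u$. Consider a walk $x_0\to x_1\to\dots\to x_r$ along distinct arcs. We could give the item of the last arc to the agent of the first, and give each other agent the item of the preceding arc, which is at her own site. By Pareto optimality, $x_0$ does not rank $x_r$ above $x_1$. Taking $x_r=x_0$ shows that the graph is acyclic.

Let $v\in U\setminus\{\rho_0\}$. Its indegree minus its outdegree equals the number of matched items at $v$ minus $p_v$, which is at most $3\nu$. This difference is also nonnegative. Indeed, if an arc leaves $v$, then Pareto optimality forces all $m_v\ge p_v$ items at $v$ to be matched. No arc leaves $o$. Hence the arcs decompose into simple paths that start at $\rho_0$, and at most $\Delta$ of these paths end outside $o$.

Consider a path that ends at $o$. By the first paragraph, each of its arcs leads to an ancestor, to a successor, or to $o$. Suppose some arc leads to an ancestor, and let $u\to v$ be the first one. The path has reached $u$ from $\rho_0$ by successor arcs alone, so it has already visited every ancestor of $u$. This contradicts its simplicity.

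All arcs from $x$ to ancestors therefore lie on the at most $\Delta$ other paths, each of which leaves $x$ at most once.
\end{proof}

Define
\[
O(x)=\Delta+\sum_{y\ne x}F(x,y).
\]
Up to the additive $\Delta$, this is the expected number of displaced agents at $x$. For a successor $z$ of $x$, let $W(x,z)$ be the sum of $F(x,y)$ over the sites $y$ that $x$ ranks below $z$. The next lemma says that agents at $z$ are displaced whether the agents at $x$ stop at $z$ or pass over it.

\begin{lemma}[Displacement propagates]\label{lem:local}
If $z$ is a successor of $x$, then
\[
O(z)\ge\sum_{u\ne z}F(u,z)\qquad\text{and}\qquad O(z)\ge(1-2\eta)\,\frac{a_z}{a_x}\,W(x,z).
\]
\end{lemma}

\begin{proof}
The first bound follows from $\sum_uF(u,z)\le m_z=a_z+2\nu$ and $\sum_yF(z,y)=a_z$.

For the second, let $\pi$ be the menu of Lemma~\ref{lem:smooth}, and let $P$ be the prefix of $x$ that ends at $z$. Then $\pi_x(V\setminus P)\le\pi_z(V\setminus P)\le\pi_z(V\setminus\{z\})$. Lemma~\ref{lem:smooth} turns this into
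\[
\frac{(1-\eta)W(x,z)-|V|n^{-8}}{a_x}\le\frac{(1+\eta)(O(z)-\Delta)+|V|n^{-8}}{a_z}.
\]
The claim follows because $(1-\eta)/(1+\eta)\ge1-2\eta$ and $(1+a_z/a_x)|V|n^{-8}\le\Delta$.
\end{proof}

\begin{lemma}[One stage]\label{lem:stage}
Let $\theta=(\sqrt e/2)^h/h$. Then $O(\rho_{i+1})\ge\theta\,O(\rho_i)-\Delta|V|$ for $0\le i<h$.
\end{lemma}

\begin{proof}
Let $\lambda'=(1-2\eta)\lambda$ and $\beta=\lambda'/(1+\lambda')$. We compare the cascade with a walk that enters each successor in turn with probability $\beta$. For $0\le t\le h$ and $0\le j\le N$, let
\[
\phi(t,j)=\Pr\bigl[\mathrm{Bin}(N-j,\beta)\ge h-t\bigr].
\]
We have $\phi(h,j)=1$. For $t<h$ we have $\phi(t,N)=0$, $\phi(t+1,j)\ge\phi(t,j)$, and
\[
\phi(t,j-1)=\beta\,\phi(t+1,j)+(1-\beta)\,\phi(t,j).
\]
For a site $x=(i,S)$, write $\phi(x)=\phi(|S|,\max S)$.

Fix $x=(i,S)$ with $t=|S|<h$, and let $z_j=(i,S\cup\{j\})$ for $j>\max S$. Put $W_j=W(x,z_j)$. Let $W_{\max S}$ be the expected number of agents at $x$ who are matched neither at $x$ nor at an ancestor. By Lemma~\ref{lem:back}, $W_{\max S}\ge O(x)-2\Delta$. Since $W_{j-1}-W_j=F(x,z_j)$, Lemma~\ref{lem:local} gives
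\[
W_{j-1}\le O(z_j)+W_j\qquad\text{and}\qquad(1-\beta)\,O(z_j)\ge\beta\,W_j .
\]
Consequently,
\begin{align*}
O(z_j)\phi(t+1,j)&+W_j\phi(t,j)-W_{j-1}\phi(t,j-1)\\
&\ge\bigl(\phi(t+1,j)-\phi(t,j)\bigr)\bigl((1-\beta)O(z_j)-\beta W_j\bigr)\ge0 .
\end{align*}
Summing over $j$ yields $\sum_jO(z_j)\phi(z_j)\ge O(x)\phi(x)-2\Delta$. Now sum over all nonterminal sites of the stage. If $T$ is its set of terminals, we obtain
\begin{equation}\label{eq:terminals}
\sum_{x\in T}\bigl(O(x)-2\Delta\bigr)\ge\phi(0,0)\,O(\rho_i)-2\Delta|V| .
\end{equation}

Next let $z=\rho_{i+1}$. By Lemmas~\ref{lem:back} and~\ref{lem:local}, the left side of \eqref{eq:terminals} is at most
\[
\sum_{x\in T}\bigl(F(x,z)+W(x,z)\bigr)\le O(z)+\frac{\sum_{x\in T}a_x}{(1-2\eta)\,a_z}\,O(z)\le3\,O(z).
\]
Finally, by \eqref{eq:stirling} and $(1-2\eta)^h\ge1/2$,
\[
\phi(0,0)\ge\binom Nh(\lambda')^h(1+\lambda')^{-N}\ge\frac{(e/2)^h}{12\sqrt h}\,e^{-h/2}\ge3\theta .\qedhere
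\]
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:po}]
There are no items at $\rho_0$, so $O(\rho_0)\ge q$. Apply Lemma~\ref{lem:stage} to each stage in turn. Since $\theta\le1/2$, the expected number of agents at $\rho_h$ who are matched elsewhere is
\[
O(\rho_h)-\Delta\ge q\theta^h-3\Delta|V| .
\]
We have $\theta^h=X2^{-N}h^{-h}$, so $q\theta^h\ge h^{8h}\ge6\Delta|V|$. Each of these agents pays $2^N$. The expected cost is therefore at least $\frac12q\theta^h2^N=\frac12qXh^{-h}$.

By \eqref{eq:opt}, some realization of $\bp$ has distortion at least $Xh^{-h}/4$. By \eqref{eq:size}, this is at least $n\,h^{-O(h)}$ in part (a) and $\sqrt n\,h^{-O(h)}$ in part (b). Since $h=\Theta(\sqrt{\log n})$, the theorem follows.
\end{proof}

\begin{remark}[The barrier at $\sqrt n$]\label{rem:barrier}
In part (b), some item at $\rho_h$ must go to an agent from another site, so $\OPT$ is at least the diameter. On square instances with this property, the exponent $1/2$ is optimal. Indeed, by \cite[Theorem~4]{ACR}, the first $n-k$ picks of RSD have expected cost at most $\frac{n-k}{k+1}\OPT$. The last $k$ picks cost at most $k\cdot\OPT$. Taking $k=\lceil\sqrt n\rceil$ shows that RSD has distortion $O(\sqrt n)$ on these instances.
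\end{remark}

\section{Discussion}

Theorem~\ref{thm:main} shows that a designer who insists on truthfulness must accept polynomial distortion, even in one dimension. The proof also identifies the cause. Without envy, agents can be moved off their own items only by closing whole neighborhoods, and in a population of growing density this pushes them in the wrong direction on balance. Three questions remain.

\paragraph{The exponent.}
For general truthful mechanisms, the optimal exponent lies between $1/7$ and $1$. With spare items, Theorem~\ref{thm:po} shows that a mechanism can improve on the exponent of RSD only by sometimes returning a Pareto dominated matching. Can deliberate waste of this kind give a truthful mechanism with distortion $n^{1-\Omega(1)}$?

\paragraph{Square instances.}
The conjecture of \cite{CHHHR} remains open as stated. By Remark~\ref{rem:barrier}, a proof must use instances whose optimum is far below their diameter. Moving even one agent across such an instance is expensive, so impersonation cannot be hidden by the noise we use.

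\paragraph{Cardinal reports.}
Our bounds concern mechanisms that receive rankings, for which truthfulness yields an inequality for every prefix. If agents report their locations instead, as in \cite{CFFHT}, these inequalities need not hold. Is the loss from truthfulness still polynomial?

\begin{thebibliography}{99}\small

\bibitem{AS98} A.~Abdulkadiro\u{g}lu and T.~S\"onmez. Random serial dictatorship and the core from random endowments in house allocation problems. \emph{Econometrica}, 66(3), 1998.

\bibitem{ACR} N.~Anari, M.~Charikar, and P.~Ramakrishnan. Distortion in metric matching with ordinal preferences. In \emph{EC}, 2023. arXiv:2305.12119.

\bibitem{AFSV} E.~Anshelevich, A.~Filos-Ratsikas, N.~Shah, and A.~A. Voudouris. Distortion in social choice problems: The first 15 years and beyond. In \emph{IJCAI}, 2021.

\bibitem{AB} E.~M. Azevedo and E.~Budish. Strategy-proofness in the large. \emph{Review of Economic Studies}, 86(1), 2019.

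\bibitem{CFFHT} I.~Caragiannis, A.~Filos-Ratsikas, S.~K.~S. Frederiksen, K.~A. Hansen, and Z.~Tan. Truthful facility assignment with resource augmentation: An exact analysis of serial dictatorship. In \emph{WINE}, 2016. arXiv:1602.08023.

\bibitem{CSS} T.-H.~H. Chan, E.~Shi, and D.~Song. Private and continual release of statistics. \emph{ACM Transactions on Information and System Security}, 14(3), 2011.

\bibitem{CHHHR} M.~Charikar, A.~Haqi, J.~Hastings, Y.~Huang, and P.~Ramakrishnan. Sublinear metric distortion for matching. arXiv:2611.05777, 2026.

\bibitem{DMNS} C.~Dwork, F.~McSherry, K.~Nissim, and A.~Smith. Calibrating noise to sensitivity in private data analysis. In \emph{TCC}, 2006.

\bibitem{DNPR} C.~Dwork, M.~Naor, T.~Pitassi, and G.~N. Rothblum. Differential privacy under continual observation. In \emph{STOC}, 2010.

\bibitem{FFZ} A.~Filos-Ratsikas, S.~K.~S. Frederiksen, and J.~Zhang. Social welfare in one-sided matchings: Random priority and beyond. In \emph{SAGT}, 2014.

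\bibitem{FGLRV} A.~Filos-Ratsikas, V.~Gkatzelis, M.~Latifian, E.~Rewinski, and A.~A. Voudouris. Optimal metric distortion for matching on the line. arXiv:2502.00149, 2025.

\bibitem{JK} M.~O. Jackson and I.~Kremer. Envy-freeness and implementation in large economies. \emph{Review of Economic Design}, 11(3):185--198, 2007.

\end{thebibliography}
\end{document}
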